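\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\noindent{\it Proof of claim.}\ }{\hfill$\triangle$\par\medskip}

\newcommand{\DF}[1]{{\bf #1\/}}
\newcommand{\Dm}{\Delta^{\min}}
\newcommand{\acn}{\vec{\chi}}
\newcommand{\lacn}{\vec{\chi}_\ell}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\f}{\varphi}
\newcommand{\sm}{\setminus}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Equitable acyclic colorings of oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
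This paper deals with partitions of an oriented graph into $k$ acyclic sets whose sizes differ by at most one. Let $f(k)$ be the largest $\Delta$ for which such a partition exists whenever each vertex has out-degree at most $\Delta$ or in-degree at most $\Delta$. Chang, DeBiasio, Kierstead, Wei, and Yan showed that $k-1\leq f(k)\leq(1+o(1))k\log_2k$ and asked whether $f(k)\geq k$. We answer this for all large $k$ by proving that $f(k)\geq k(\log k)^{1/2-o(1)}$. As a consequence, a conjecture of Kawarabayashi and Picasarri-Arrieta on the dichromatic number of oriented graphs holds, even for equitable colorings. The proof uses random partial transversals of a cover whose colors are intervals.
\end{abstract}

\section{Introduction}

The subject of this paper is the Hajnal--Szemer\'edi problem for oriented graphs, where the color classes must be acyclic and of almost equal size. We bound only the smaller of the two degrees of each vertex, and show that the number of colors needed is sublinear in this bound.

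Section~\ref{sect:prelim} fixes the notation, lists the probabilistic tools, and describes the two open problems that we address together with the earlier work on them. In Section~\ref{sect:main} we pass from oriented graphs to certain digraphs of bounded degree, state our main results, Theorems~\ref{thm:equitable} and~\ref{thm:list}, and derive their consequences. Section~\ref{sect:intervals} introduces interval covers and uses them to color these digraphs and to find acyclic sets of prescribed size in them. The main results are proved in Section~\ref{sect:proofs}. Section~\ref{sect:concluding} records where the methods come from and what remains open.

\section{Preliminaries}
\label{sect:prelim}

We write $[a,b]$ for the set of integers between $a$ and $b$, and $\log$ for the natural logarithm. A statement holds for \DF{large} $d$ if it holds for all $d$ above some absolute constant.

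\subsection{Graphs and digraphs}

Digraphs are finite and have neither loops nor parallel arcs. Two opposite arcs form a \DF{digon}, and an \DF{oriented graph} is a digraph without digons. Let $D$ be a digraph. For a vertex $v$, the sets $N^+(v)$ and $N^-(v)$ consist of its out-neighbors and its in-neighbors, and their sizes are $d^+(v)$ and $d^-(v)$. A \DF{neighbor} of $v$ is an element of $N(v)=N^+(v)\cup N^-(v)$, and $N[v]=N(v)\cup\{v\}$. Distances are measured in the underlying graph. Put
\[
\Dm(D)=\max_{v\in V(D)}\min\{d^+(v),d^-(v)\}.
\]
A vertex set is \DF{acyclic} if it induces no directed cycle, and \DF{digon-free} if it induces no digon. An \DF{acyclic $k$-coloring} is a partition of $V(D)$ into $k$ acyclic sets, some of which may be empty. A partition is \DF{equitable} if the sizes of its parts differ by at most one. The \DF{dichromatic number} $\acn(D)$ is the least $k$ for which $D$ has an acyclic $k$-coloring. The \DF{list-dichromatic number} $\lacn(D)$ is the least $k$ such that, given a list of $k$ colors at each vertex, one can color the vertices from their lists so that every color class is acyclic.

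\subsection{Probabilistic tools}

We use the lopsided form of the Local Lemma (see \cite{AS,ES}).

\begin{lemma}
\label{lem:LLL}
Let $E_1,\dots,E_n$ be events, and let $p\geq0$ and $t\geq1$ satisfy $4pt\leq1$. Suppose that for each $i$ there is a set $\Gamma_i$ of at most $t$ indices such that $\PP(E_i\mid\bigcap_{h\in S}\overline{E_h})\leq p$ for every index set $S$ disjoint from $\Gamma_i$ for which this is defined. Then with positive probability none of the events occurs.
\end{lemma}

We also need two Chernoff bounds. A sum of independent indicator variables with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$. Next, let $Y_1,\dots,Y_q$ be revealed in turn, with $0\leq Y_i\leq1$, and suppose that each has conditional mean at least $p$ given the past. Then $\EE\,e^{-\sum Y_i}\leq e^{-(1-1/e)pq}$, and so
\begin{equation}
\label{eq:chernoff}
\PP(Y_1+\dots+Y_q\leq pq/2)\leq e^{-pq/8}.
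\end{equation}

\begin{proposition}
\label{prop:split}
Let $d$ be large, let $M\in\mathbb N$ satisfy $1\leq M\leq\sqrt d$, and let $H$ be a digraph with $|N[v]|\leq d$ for all $v$. Then every set $V'\subseteq V(H)$ has an equitable partition into $M$ parts such that each vertex of $H$ has at most $2d/M$ neighbors in each part.
\end{proposition}

\begin{proof}
Cut $V'$ into blocks of size $M$ and at most one smaller block. Map each block to $[1,M]$ by an independent uniformly random injection. This gives an equitable partition. The number of neighbors of a vertex $v$ in part $i$ is a sum of independent indicators, one for each block, and its mean is at most $d/M$. So it exceeds $2d/M$ with probability at most $e^{-\sqrt d/3}$. This event shares a block with at most $M^2d^2\leq d^3$ events of the same kind, and Lemma~\ref{lem:LLL} applies.
\end{proof}

\subsection{Equitable coloring of oriented graphs versus equitable coloring of graphs}

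In 1970, Hajnal and Szemer\'edi \cite{HS} proved that a graph of maximum degree at most $k-1$ has an equitable proper $k$-coloring. Czygrinow, DeBiasio, Kierstead, and Molla \cite{CDKM} extended this to acyclic colorings of digraphs with $d^+(v)+d^-(v)\leq 2k-1$ for all $v$. In 2026, Chang, DeBiasio, Kierstead, Wei, and Yan \cite{CDKWY} obtained the following stronger form, which settled a conjecture of Treglown.

\begin{theorem}[\cite{CDKWY}]
\label{thm:CDKWY}
Every digraph $D$ with $\Dm(D)\leq k-1$ has an equitable acyclic $k$-coloring.
\end{theorem}

Complete digraphs show that the bound is sharp, but they consist of digons. For $k\geq2$, let $f(k)$ be the largest integer $\Delta$ such that every \emph{oriented} graph $D$ with $\Dm(D)\leq\Delta$ has an equitable acyclic $k$-coloring. Chang et al.\ \cite[Section~3]{CDKWY} ask for the value of $f(k)$, and in particular whether $f(k)\geq k$ for all $k\geq2$. They show that $f(2)=2$ and
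\begin{equation}
\label{eq:known}
k-1\leq f(k)\leq(1+o(1))\,k\log_2k.
\end{equation}
They also show that $f(k)\geq k$ for even $k$ if the Chen--Lih--Wu conjecture holds for $k$.

Little more has been published when the class sizes are free. Picasarri-Arrieta \cite{PA} proved that an oriented graph with $\Dm\leq k$ has an acyclic $k$-coloring if $k\geq2$. For large $k$, Harutyunyan, Kawarabayashi, Picasarri-Arrieta, and Puig i Surroca \cite{HKPP} saved one further color. Kawarabayashi and Picasarri-Arrieta \cite[Conjecture~8.2]{KP} conjectured that a constant proportion of the colors can be saved. For oriented graphs their conjecture, as stated in \cite{CDKWY}, says that there is an $\varepsilon>0$ such that every oriented graph $D$ satisfies
\begin{equation}
\label{eq:KP}
\acn(D)\leq\big\lceil(1-\varepsilon)(\Dm(D)+1)+2\varepsilon\big\rceil.
\end{equation}
They suggest that $\varepsilon=1/2$ may work. Savings by a constant factor are known when both degrees of every vertex are bounded \cite{Golowich,KP}. In that setting Erd\H{o}s and Neumann-Lara \cite{Erdos} conjectured that $O(\Delta/\log\Delta)$ colors suffice.

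\section{Tame digraphs and main results}
\label{sect:main}

A bound on $\Dm$ does not bound the number of neighbors of a vertex. The first proposition removes this difficulty at the cost of introducing digons. Call a digraph $H$ \DF{$d$-tame} if $|N[v]|\leq d$ for every vertex $v$ and $V(H)$ can be partitioned into at most $(\log d)^2$ digon-free sets.

\begin{proposition}
\label{prop:tame}
Let $\Delta\geq1$ be an integer, and let $D$ be an oriented graph with $\Dm(D)\leq\Delta$. Then there is a digraph $H$ on $V(D)$ with the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item Every acyclic set of $H$ is acyclic in $D$.
\item Every vertex has fewer than $5\Delta$ neighbors in $H$.
\item $V(H)$ can be partitioned into at most $2\lceil\log_2\Delta\rceil+4$ digon-free sets of $H$.
\end{enumerate}
In particular, $H$ is $5\Delta$-tame for large $\Delta$.
\end{proposition}

\begin{proof}
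Let $X$ be the set of vertices of out-degree at most $\Delta$, and let $Y=V(D)\sm X$. All vertices of $Y$ have in-degree at most $\Delta$. There is a real function $\pi\geq1$ on $X$ such that
\begin{equation}
\label{eq:pi}
\pi(v)=1+\frac1{2\Delta}\sum_{u\in N_D^-(v)\cap X}\pi(u)\qquad\text{for all }v\in X.
\end{equation}
Indeed, the linear part of the right-hand side is a nonnegative operator of $\ell_1$-norm at most $1/2$, so its Neumann series converges. Define $\pi$ on $Y$ in the same way, with $N_D^+(v)\cap Y$ in place of $N_D^-(v)\cap X$. The \DF{level} of $v$ is $\lfloor\log_2\pi(v)\rfloor$.

A \DF{layer} consists of all vertices of $X$, or all vertices of $Y$, of one level. List first the layers of $Y$ by decreasing level, and then the layers of $X$ by increasing level. Obtain $H$ from $D$ as follows. Keep the arcs inside layers, delete the arcs that go to a later layer, and replace each arc that goes to an earlier layer by a digon.

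An acyclic set of $H$ contains no digon of $H$, so it induces no arc of $D$ going to an earlier layer. A directed cycle of $D$ inside this set would therefore lie in one layer and be a cycle of $H$. This proves (a).

For (b) we may assume by symmetry that $v\in X$. A neighbor of $v$ in $H$ is either one of its at most $\Delta$ out-neighbors in $D$, or an in-neighbor $u\in X$ whose level is at least that of $v$. In the second case $\pi(u)>\pi(v)/2$, and by \eqref{eq:pi} there are fewer than $4\Delta$ such vertices.

Finally, let $P=\lceil\log_2\Delta\rceil+2$. A digon of $H$ inside $X$ comes from an arc $uv$ of $D$ in which $u$ has higher level than $v$. By \eqref{eq:pi} we have $\pi(u)<2\Delta\pi(v)$, so the two levels differ by less than $P$. The same holds inside $Y$. Splitting each of $X$ and $Y$ according to the level modulo $P$ proves (c).
\end{proof}

When the classes are very small, no degree condition is needed. This is known in a sharper form (see \cite[Section~3]{CDKWY}), but the short argument below is enough for us.

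\begin{proposition}
\label{prop:small}
Let $D$ be an oriented graph of order $n$, and let $s=\lfloor n/k\rfloor$. If $k\geq2\cdot4^s$, then $D$ has an equitable acyclic $k$-coloring.
\end{proposition}

\begin{proof}
We may assume that $s\geq1$. Fix $s_1,\dots,s_k\in\{s,s+1\}$ with sum $n$, and let $m=4^s$. A vertex can be added to any acyclic set that misses either its in-neighbors or its out-neighbors. By induction, any $2^{t-1}$ vertices of $D$ therefore contain an acyclic set of size $t$.

Greedily choose disjoint acyclic sets $T_i$ of size $s_{2i-1}+s_{2i}-1$ for $i\in[1,m]$, and further ones of sizes $s_{2m+1},\dots,s_k$. This is possible since all these sizes are at most $2s+1$ and at least $m$ vertices are unused at every step. Exactly $m$ vertices $v_1,\dots,v_m$ remain. One of $N^+(v_i)$ and $N^-(v_i)$ contains at most half of $T_i$, so it misses at least $s_{2i-1}-1$ vertices of $T_i$. Hence $T_i\cup\{v_i\}$ splits into acyclic sets of sizes $s_{2i-1}$ and $s_{2i}$.
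\end{proof}

We can now state the main results. Their proofs are given in Section~\ref{sect:proofs}, after the necessary facts about tame digraphs.

\begin{theorem}
\label{thm:equitable}
For large $k$, every oriented graph $D$ with
\[
\Dm(D)\leq10^{-6}\,\frac{k\,(\log k)^{1/2}}{(\log\log k)^{3/2}}
\]
has an equitable acyclic $k$-coloring.
\end{theorem}

\begin{theorem}
\label{thm:list}
For large integers $\Delta$, every oriented graph $D$ with $\Dm(D)\leq\Delta$ satisfies
\[
\lacn(D)\leq4100\,\Delta\sqrt{\frac{\log\log\Delta}{\log\Delta}}.
\]
\end{theorem}

The first theorem answers the question of Chang et al.\ for large $k$.

\begin{corollary}
\label{cor:f}
We have $f(k)\geq k(\log k)^{1/2-o(1)}$. In particular, $f(k)/k\to\infty$, and $f(k)\geq k$ for all but finitely many $k$.
\end{corollary}

It also proves \eqref{eq:KP}, with an equitable coloring.

\begin{corollary}
\label{cor:KP}
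There is an $\varepsilon>0$ such that every oriented graph $D$ has an equitable acyclic $k$-coloring for every integer $k\geq(1-\varepsilon)(\Dm(D)+1)+2\varepsilon$. If $\Dm(D)$ is large, then the same holds with $\varepsilon=1/2$.
\end{corollary}

\begin{proof}
Choose $k_1\geq 2$ such that $f(k)\geq2k$ for all $k\geq k_1$. Let $\varepsilon=1/(2k_1)$ and $\Delta=\Dm(D)$. If $\Delta>2k_1$, then every $k\geq\Delta/2$ satisfies $f(k)\geq\Delta$, which gives both statements. If $\Delta\leq2k_1$, then $k\geq\Delta+1-\varepsilon(\Delta-1)>\Delta$, and Theorem~\ref{thm:CDKWY} applies.
\end{proof}

\section{Interval covers and acyclic sets}
\label{sect:intervals}

Throughout this section, $d$ is large and $H$ is a $d$-tame digraph. We put
\[
\kappa=\sqrt{\log d\cdot\log\log d},\qquad j=j(d)=\Big\lfloor\frac{\log d}{100\kappa}\Big\rfloor,\qquad b=2j,\qquad\theta=be^\kappa.
\]
Thus $j=(1+o(1))\frac1{100}\sqrt{\log d/\log\log d}$.

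\subsection{Labelings and the reduction}

An \DF{interval} of \DF{depth} $t\geq0$ is a set $J=\{x\in\mathbb R: ib^{-t}\leq x<(i+1)b^{-t}\}$ with $i\in[0,b^t-1]$, and we write $t=\dep(J)$. It is the union of $b$ intervals of depth $t+1$, its \DF{children}. An interval $J$ \DF{precedes} $J'$ if every point of $J$ is smaller than every point of $J'$.

A \DF{labeling} $\f$ assigns an interval to each vertex of a set $\dom\f\subseteq V(H)$ in such a way that $\f(u)$ precedes $\f(v)$ for every arc $uv$ with both ends in $\dom\f$. So a labeling is an independent partial transversal of a cover in which each vertex has all intervals as its colors. The domain of a labeling is acyclic. The \DF{weight} of $\f$ is
\[
w(\f)=\prod_{v\in\dom\f}\theta^{-\dep(\f(v))}.
\]
Since $\sum_J\theta^{-\dep(J)}=\sum_{t\geq0}e^{-\kappa t}\leq2$, the total weight of all labelings is finite.

As in the reduction method of Picasarri-Arrieta and Stiebitz \cite{PS}, we fix a partial transversal and record what it leaves to the other vertices. Let $\psi$ be a labeling, and let $W$ be a vertex set disjoint from $\dom\psi$. An interval $J$ is \DF{available} at $u\in W$ if giving $u$ the label $J$ extends $\psi$ to a labeling. The labeled in-neighbors of $u$ restrict $J$ from the left, and the labeled out-neighbors restrict it from the right. In particular,
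\begin{equation}
\label{eq:children}
\text{if $J$ is available at $u$, then so are its children.}
\end{equation}
A labeling $\f$ with domain in $W$ can be combined with $\psi$ if and only if it uses only available intervals. Given a real function $\lambda$ on $W$ with $0\leq\lambda\leq1$, put
\[
Z_i=\sum_\f w(\f)\prod_{u\in\dom\f}\lambda(u),
\]
where the sum is over all such $\f$ with $|\dom\f|=i$. Let $Z_{<j}=Z_0+\dots+Z_{j-1}$, and note that $Z_0=1$.

The next lemma says that if the small extensions of $\psi$ have large weight, then the large extensions have much larger weight.

\begin{lemma}
\label{lem:local}
If $|W|\leq d$, then $Z_{<j}\leq d^{1/4}$ or $Z_{<j}\leq d^{-1/8}Z_{2j}$.
\end{lemma}

\begin{proof}
Let $a=Z_1$, so that $Z_i\leq a^i$. Since $d^{1/(4j)}\geq e^{25\kappa}\geq2$, the first outcome holds if $a\leq d^{1/(4j)}$. Assume that $a>d^{1/(4j)}$. Then $a\geq e^{25\kappa}$ and $Z_{<j}\leq a^j$.

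Let $t=\lceil\kappa^{-1}\log d\rceil$. The intervals of depth greater than $t$ contribute at most $2de^{-\kappa(t+1)}\leq a/2$ to $Z_1$. There are at most $2b^t$ other intervals, and $V(H)$ is a union of at most $(\log d)^2$ digon-free sets. Hence there are an interval $J$ and a digon-free set $S_0\subseteq W$ such that $J$ is available at every vertex of $S_0$ and
\[
\lambda(S_0)\,\theta^{-\dep(J)}\geq\frac a{4b^t(\log d)^2},
\]
where $\lambda(S)=\sum_{u\in S}\lambda(u)$. We have $t\log b\leq\kappa+\log\log d$ and $b=o(\kappa)$, so $4b^t(\log d)^2\cdot5^b\theta\leq e^{3\kappa}$. It follows that
\begin{equation}
\label{eq:S0}
\lambda(S_0)\,5^{-b}\,\theta^{-\dep(J)-1}\geq ae^{-3\kappa}\geq a^{3/4}.
\end{equation}
In particular, $\lambda(S_0)5^{-b}\geq20$.

Consider a set $S\subseteq S_0$ with $x=\lambda(S)\geq20$. As $S$ is digon-free,
\[
\sum_{u\in S}\lambda(u)\,\lambda(N^-(u)\cap S)\leq x^2/2.
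\]
So the vertices $u\in S$ with $\lambda(N^-(u)\cap S)<3x/4$ have total $\lambda$-value at least $x/3$. For each of them, the set $S\sm(N^-(u)\cup\{u\})$ has $\lambda$-value at least $x/4-1\geq x/5$.

Starting from $S_0$, apply this $b$ times, each time choosing such a vertex $u$ and passing to the smaller set. We obtain sequences $(u_1,\dots,u_b)$ of distinct vertices of $S_0$ with no arc from a later vertex to an earlier one. The sum of $\prod_i\lambda(u_i)$ over these sequences is at least
\[
\prod_{i=0}^{b-1}\frac{\lambda(S_0)5^{-i}}3\geq\big(\lambda(S_0)5^{-b}\big)^b.
\]
Label $u_i$ with the $i$th child of $J$ from the left. By \eqref{eq:children}, this gives a labeling counted by $Z_{2j}$, and distinct sequences give distinct labelings. Now \eqref{eq:S0} yields $Z_{2j}\geq a^{3j/2}$. Therefore $Z_{<j}/Z_{2j}\leq a^{-j/2}\leq d^{-1/8}$.
\end{proof}

\subsection{Coloring tame digraphs}

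\begin{theorem}
\label{thm:tamecol}
For large $d$, every $d$-tame digraph $H$ satisfies $\lacn(H)\leq\lceil8d/j(d)\rceil$.
\end{theorem}

\begin{proof}
Give each vertex $v$ a list $L(v)$ of $q=\lceil8d/j\rceil$ colors. A \DF{state} consists of one labeling $\f_c$ for each color $c$, where the domains are pairwise disjoint and $c\in L(v)$ for all $v\in\dom\f_c$. Choose a state at random, with probability proportional to $\prod_cw(\f_c)$.

A vertex is \DF{blank} if it lies in no domain. A color $c\in L(v)$ is \DF{free} at $v$ if $\dom\f_c$ misses $N[v]$. Let $y=\lceil d^{2/3}\rceil$. Let $B_v$ be the event that fewer than $y$ colors are free at $v$. Let $C_v$ be the event that at least $y$ neighbors $u$ of $v$ are blank and do not satisfy $B_u$.

\begin{claim}
\label{claim:BC}
Conditionally on any restriction of the state to $V(H)\sm N[v]$, each of $B_v$ and $C_v$ has probability at most $d^{-10}$.
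\end{claim}

\begin{proofclaim}
Go through the colors $c\in L(v)$ in turn. For each one, resample the restriction of $\f_c$ to $N[v]$ from its conditional distribution given everything else. Each step preserves the distribution of the state and leaves the other labelings unchanged.

At the step for $c$, apply Lemma~\ref{lem:local} with $\lambda=1$. Here $\psi$ is the restriction of $\f_c$ to $V(H)\sm N[v]$, and $W$ consists of the vertices of $N[v]$ that have $c$ in their list and lie in no other domain. The step labels exactly $i$ vertices with probability $Z_i/Z$, where $Z=\sum_iZ_i$. Put $Y_c=1$ if it labels no vertex, $Y_c=d^{-1/4}$ if it labels at least $j$ vertices, and $Y_c=0$ otherwise.

If $Z_{<j}\leq Z/2$, then $Y_c$ has conditional mean at least $d^{-1/4}/2$. Otherwise the second outcome of the lemma is impossible. Then $Z<2d^{1/4}$, and the conditional mean is at least $1/Z>d^{-1/4}/2$. By \eqref{eq:chernoff}, with probability at least $1-d^{-10}$ we have
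\[
\sum_{c\in L(v)}Y_c\geq qd^{-1/4}/4\geq2d^{3/4}/j.
\]
Since the domains are disjoint, at most $d/j$ colors end up with $j$ or more vertices in $N[v]$. So at least $d^{3/4}/j\geq y$ colors are free at $v$. This proves the bound for $B_v$.

Next fix $T\subseteq N(v)$ with $|T|=y$. Consider a state in which every vertex of $T$ is blank and has at least $y$ free colors. There are at least $y!$ ways to give these vertices distinct free colors, using the interval of depth $0$ as label. Each way produces a state of the same weight and with the same restriction to $V(H)\sm N[v]$. The original state is recovered by making $T$ blank. Hence the states under consideration have total conditional probability at most $1/y!$. Summing over $T$, the conditional probability of $C_v$ is at most $\binom dy/y!\leq(e^2d/y^2)^y\leq d^{-10}$.
\end{proofclaim}

The event $B_u\cup C_u$ is determined by the state on the vertices at distance at most $2$ from $u$. If $u$ has distance at least $4$ from $v$, then none of these vertices lies in $N[v]$. At most $d^3$ vertices have distance at most $3$ from $v$. By Claim~\ref{claim:BC} and Lemma~\ref{lem:LLL}, there is a state in which none of the events $B_v$ and $C_v$ occurs.

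In this state every blank vertex has at least $y$ free colors and fewer than $y$ blank neighbors. Color $\dom\f_c$ with $c$. Then greedily give each blank vertex a free color that no neighbor has received. Each color class consists of the domain of a labeling together with vertices that have no neighbor in the class, so it is acyclic.
\end{proof}

\subsection{Acyclic sets of prescribed size}

A small vertex set $U$ need not contain an acyclic set as large as the classes we want. The next theorem finds a class of the right size that still takes a fair share of $U$, by filling it up from a larger set $F$.

\begin{theorem}
\label{thm:fill}
Let $d$ be large, and let $H$ be a $d$-tame digraph. Let $U$ and $F$ be disjoint vertex sets, and let $s$ be an integer such that
\[
s\geq\frac{\log d}{10},\qquad\frac{|F|}d\leq s\leq\frac{j(d)|F|}{50d},\qquad|U|\geq\frac{|F|}{(\log d)^2}.
\]
Then there is an acyclic set $I\subseteq U\cup F$ of size $s$ such that $I\subseteq U$ or $|I\cap U|\geq j(d)|U|/(4d)$.
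\end{theorem}

\begin{proof}
We may assume that every acyclic set has fewer than $s$ vertices in $U$. Let $F'$ be the set of vertices of $F$ with at most $2d|U|/|F|$ neighbors in $U$. Counting adjacent pairs shows that $|F'|\geq|F|/2$. Put $\beta=(\log d)/(10s)$, so that $\beta\leq1$. Choose a random labeling $\f$ with domain $I\subseteq U\cup F'$, with probability proportional to
\[
w(\f)\;d^{-|I\cap F'|/2}\;e^{-\beta\binom{|I|}2}.
\]
The second factor gives priority to $U$, and the third limits the size of $I$.

\begin{claim}
\label{claim:size}
We have $\PP(|I|>6s)\leq d^{-1/10}$ and $\EE|I|\leq7s$.
\end{claim}

\begin{proofclaim}
Let $v\in F'$. Compare each labeling with $v\in I$ and $|I|>6s$ to the one obtained by removing the label of $v$. Summing over the possible labels of $v$ gives
\[
\PP(v\in I\text{ and }|I|>6s)\leq2d^{-1/2}e^{-6\beta s}=2d^{-11/10}.
\]
If $|I|>6s$, then $|I\cap F'|\geq5|I|/6$, because $|I\cap U|<s$. So the contribution of the event $|I|>6s$ to $\EE|I|$ is at most $3|F|d^{-11/10}\leq3sd^{-1/10}$. Both bounds follow.
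\end{proofclaim}

Put $t_v=6s$ for $v\in U$ and $t_v=s$ for $v\in F'$. Let $A_v$ be the event that $|I|\leq t_v$ and $|I\cap N[v]|<j$.

\begin{claim}
\label{claim:Av}
Every $v\in U\cup F'$ satisfies $\PP(A_v)\leq d^{17/20}\,\PP(v\in I)+d^{-1/9}$.
\end{claim}

\begin{proofclaim}
We prove the inequality conditionally on the restriction $\psi$ of $\f$ to $V(H)\sm N[v]$. Let $h=|\dom\psi|$. We may assume that $h\leq t_v$, as otherwise $A_v$ cannot occur.

Let $W=N[v]\cap(U\cup F')$. Define $\lambda=e^{-\beta h}$ on $W\cap U$ and $\lambda=d^{-1/2}e^{-\beta h}$ on $W\cap F'$. By the choice of $t_v$, we have $\lambda(v)\geq d^{-3/5}$. Since $\binom{h+i}2=\binom h2+hi+\binom i2$, the conditional probability that $|I\cap N[v]|=i$ equals $Z_ie^{-\beta\binom i2}/Z$, where $Z$ is the sum of these numerators over all $i$. Hence $\PP(A_v\mid\psi)\leq Z_{<j}/Z$.

No neighbor of $v$ lies in $\dom\psi$, so the interval of depth $0$ is available at $v$. This gives $\PP(v\in I\mid\psi)\geq d^{-3/5}/Z$. In the first outcome of Lemma~\ref{lem:local}, we obtain
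\[
\PP(A_v\mid\psi)\leq d^{1/4}/Z\leq d^{17/20}\,\PP(v\in I\mid\psi).
\]
In the second outcome we use $Z\geq Z_{2j}e^{-2j^2}$ and $j^2=o(\log d)$. They give $\PP(A_v\mid\psi)\leq d^{-1/8}e^{2j^2}\leq d^{-1/9}$.
\end{proofclaim}

Let $S\in\{U,F'\}$. Then $|S|\geq|F|/(\log d)^2$, and so $s\leq j(\log d)^2|S|/d$. By Claims~\ref{claim:size} and~\ref{claim:Av},
\[
\sum_{v\in S}\PP(A_v)\leq7sd^{17/20}+d^{-1/9}|S|=o(|S|).
\]
By Markov's inequality and Claim~\ref{claim:size}, there is an outcome with $|I|\leq6s$ in which $A_v$ fails for at least half of the vertices of $U$ and for at least half of the vertices of $F'$. Fix such an outcome.

If $|I|\leq s$, then $j|F|/4\leq\sum_{v\in F'}|I\cap N[v]|\leq sd$, contrary to the upper bound on $s$. So $|I|>s$. Furthermore,
\[
\frac{j|U|}2\leq\sum_{u\in I}|N[u]\cap U|\leq d\,|I\cap U|+6s\cdot\frac{2d|U|}{|F|}\leq d\,|I\cap U|+\frac{j|U|}4.
\]
Thus $|I\cap U|\geq j|U|/(4d)$. Any subset of $I$ of size $s$ that contains $I\cap U$ is as required.
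\end{proof}

\section{Proofs of Theorems~\ref{thm:equitable} and~\ref{thm:list}}
\label{sect:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $H$ be the $5\Delta$-tame digraph given by Proposition~\ref{prop:tame}. By part (a) of that proposition and Theorem~\ref{thm:tamecol},
\[
\lacn(D)\leq\lacn(H)\leq\Big\lceil\frac{40\Delta}{j(5\Delta)}\Big\rceil=(4000+o(1))\,\Delta\sqrt{\frac{\log\log\Delta}{\log\Delta}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equitable}]
All asymptotic statements refer to $k\to\infty$ and are uniform in $D$. Put
\[
\Delta=\Big\lfloor10^{-6}\,\frac{k(\log k)^{1/2}}{(\log\log k)^{3/2}}\Big\rfloor,\qquad d=5\Delta,\qquad g=\frac dk.
\]
Then $g\to\infty$, $g=o(j(d))$, and $g^2=o(\log d)$. Let $n=|V(D)|$ and $s=\lfloor n/k\rfloor$, and fix $s_1,\dots,s_k\in\{s,s+1\}$ with sum $n$. By Proposition~\ref{prop:small}, we may assume that $2\cdot4^s>k$. Hence $s\geq(\log d)/2$ and $s/g\to\infty$.

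Let $H$ be the digraph given by Proposition~\ref{prop:tame}. From now on, neighbors and acyclic sets are those of $H$. It suffices to partition $V(H)$ into acyclic sets of sizes $s_1,\dots,s_k$. Put
\[
m=\lfloor k/10\rfloor\qquad\text{and}\qquad r=8\Big\lfloor\frac s{2400g}\Big\rfloor.
\]
Then
\begin{equation}
\label{eq:mr}
mr=(1+o(1))\frac n{3000g}\qquad\text{and}\qquad\frac{2rd}s\leq\frac k{150}\leq\frac m4.
\end{equation}
By Theorem~\ref{thm:tamecol}, we have $\acn(H)=o(k)$. In particular,
\begin{equation}
\label{eq:chiH}
\acn(H)\leq m/8.
\end{equation}

We first set aside $m$ acyclic sets, each of which will form two classes after receiving $r$ more vertices. We also set aside a sparse set $Q$ that will supply most of these vertices.

\begin{claim}
\label{claim:reserve}
There is a partition of $V(H)$ into sets $Q,S_1,\dots,S_m,V'$ such that:
\begin{enumerate}[label={\rm(\alph*)}]
\item $|Q|=7mr/8$, and every vertex of $H$ has at most $m/100$ neighbors in $Q$;
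\item each $S_i$ is acyclic and has size $s_{2i-1}+s_{2i}-r$;
\item $|V'|\geq n/2$.
\end{enumerate}
\end{claim}

\begin{proofclaim}
Apply Proposition~\ref{prop:split} to $V(H)$ with $\lceil2500g\rceil$ parts. By \eqref{eq:mr}, each part has at least $mr$ vertices. Each vertex has at most $k/1250\leq m/100$ neighbors in each part. Take $Q$ inside one part.

The sets $Q,S_1,\dots,S_m$ are to contain $(1/5+o(1))n$ vertices in total. By \eqref{eq:chiH}, any $n/2$ vertices contain an acyclic set of size at least $4n/m\geq2s+2$. So the sets $S_i$ can be chosen greedily.
\end{proofclaim}

Note that
\begin{equation}
\label{eq:Vprime}
|V'|=s_{2m+1}+\dots+s_k+mr/8.
\end{equation}

\begin{claim}
\label{claim:tile}
$V'$ contains disjoint acyclic sets of sizes $s_{2m+1},\dots,s_k$.
\end{claim}

\begin{proofclaim}
Let $M=\lceil g^2\rceil$, $n'=|V'|/M$, $d'=\lceil5d/M\rceil$, and $j'=j(d')$. Then $2M\leq\log d$, $d'\leq6d/M$, and $\log d'=(1+o(1))\log k$. Consequently,
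\begin{equation}
\label{eq:gj}
\frac{g\log\log d}{j'}=(1+o(1))\cdot5\cdot10^{-4}\leq10^{-3}.
\end{equation}
By Proposition~\ref{prop:split}, there is an equitable partition $V_1,\dots,V_M$ of $V'$ such that each vertex has at most $2d/M$ neighbors in each part. By Proposition~\ref{prop:tame}(c), each digraph $H[V_i\cup V_{i+1}]$ is $d'$-tame.

We choose disjoint acyclic sets one at a time, of sizes $s_{2m+1},s_{2m+2},\dots$, where $s_i=s$ for $i>k$. The choice proceeds in phases $i=1,\dots,M-1$. During phase $i$, let $U$ and $F$ be the current sets of unused vertices in $V_i$ and $V_{i+1}$, respectively. As long as $|U|\geq n'/M$, we obtain the next set by applying Theorem~\ref{thm:fill} to $H[V_i\cup V_{i+1}]$ with parameter $d'$.

We check first that this theorem applies whenever $|F|\geq n'/2$. As $|F|\leq2n'$ and $n/(2M)\leq n'\leq n/M$, we then have
\[
\frac s{24g}\leq\frac n{24d}\leq\frac{|F|}{d'}\leq\frac{2n}{5d}\leq s.
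\]
Since $j'/g\to\infty$, this gives $s+1\leq j'|F|/(50d')$. Moreover, $s\geq(\log d')/10$ and $|U|\geq|F|/(2M)\geq|F|/(\log d')^2$. So all hypotheses hold, for both sizes $s$ and $s+1$.

We check next that $|F|$ never drops below $n'/2$. At the start of the phase, $F=V_{i+1}$ and $|U|\leq2n'$. A step that uses a vertex of $F$ multiplies $|U|$ by at most $1-j'/(4d')$. By \eqref{eq:gj}, the number of such steps in the phase is at most
\[
1+\frac{4d'}{j'}\log(2M)\leq1+\frac{24\,gk\log\log d}{Mj'}\leq\frac k{40M}.
\]
Together these steps use at most $2sk/(40M)\leq n'/10$ vertices of $F$. As $|V_{i+1}|\geq n'-1$, the bound $|F|\geq n'/2$ holds throughout.

After the last phase, fewer than $n'/M$ vertices are unused in each of $V_1,\dots,V_{M-1}$. So at most $3n'\leq3n/g^2$ vertices of $V'$ are unused, which is less than $mr/8$ by \eqref{eq:mr}. By \eqref{eq:Vprime}, more than $k-2m$ sets have been chosen. We keep the first $k-2m$ of them.
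\end{proofclaim}

Let $U_0$ be the set of vertices of $V'$ that lie in none of the sets of Claim~\ref{claim:tile}. Then $|U_0|=mr/8$ and $|U_0\cup Q|=mr$.

\begin{claim}
\label{claim:absorb}
$U_0\cup Q$ can be partitioned into acyclic sets $R_1,\dots,R_m$ of size $r$ such that, for each $i$, at most $s$ vertices of $S_i$ have a neighbor in $R_i$.
\end{claim}

\begin{proofclaim}
By \eqref{eq:chiH}, we can partition $U_0$ into at most $m/8+|U_0|/r=m/4$ acyclic \DF{pieces}, each of size at most $r$. The vertices of a piece have at most $rd$ neighbors in total. By \eqref{eq:mr}, there are at most $m/4$ indices $i$ for which more than $s/2$ of these neighbors lie in $S_i$. So we can greedily assign the pieces to distinct indices $i$ in such a way that each piece has at most $s/2$ neighbors in its set $S_i$. Initially, let $R_i$ be the piece assigned to $i$, or the empty set if there is none.

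Say that $v\in Q$ \DF{fits} $i$ if it has at most $s/(2r)$ neighbors in $S_i$. By \eqref{eq:mr}, each $v\in Q$ fits all but at most $m/4$ indices. For fixed $i$ we have $|S_i|\leq3s$, so by Claim~\ref{claim:reserve}(a) the number of vertices of $Q$ that do not fit $i$ is at most
\[
3s\cdot\frac m{100}\cdot\frac{2r}s=\frac{6mr}{100}.
\]

Distribute as many vertices of $Q$ as possible among the sets $R_i$, subject to two rules. Each $R_i$ has size at most $r$, and each vertex of $Q\cap R_i$ fits $i$ and has no neighbor in $R_i$.

Suppose that some $v\in Q$ is not placed. Then $|R_i|<r$ for some $i$. Consider the indices $h$ such that no piece was assigned to $h$, the vertex $v$ fits $h$, and $v$ has no neighbor in $R_h$. There are at least $m-m/4-m/4-m/100\geq m/3$ of them. By maximality, each of the corresponding sets $R_h$ consists of $r$ vertices of $Q$. In particular, $h\neq i$.

At most $6mr/100$ vertices of $Q$ do not fit $i$, and at most $mr/100$ have a neighbor in $R_i$. Hence one of these sets $R_h$ contains a vertex $u$ that fits $i$ and has no neighbor in $R_i$. Moving $u$ to $R_i$ and putting $v$ into $R_h$ respects both rules. This contradicts maximality.

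So all of $Q$ is placed, and every $R_i$ has size $r$. Each $R_i$ consists of at most one piece together with vertices that have no neighbor in $R_i$, so it is acyclic. Its vertices have at most $s/2+r\cdot s/(2r)=s$ neighbors in $S_i$.
\end{proofclaim}

Let $i\in[1,m]$. By Claim~\ref{claim:absorb}, at least $|S_i|-s\geq s_{2i-1}-r$ vertices of $S_i$ have no neighbor in $R_i$. Adding $s_{2i-1}-r$ of them to $R_i$ gives an acyclic set of size $s_{2i-1}$. The rest of $S_i$ is an acyclic set of size $s_{2i}$. These $2m$ sets and the sets of Claim~\ref{claim:tile} form the required partition of $V(H)$.
\end{proof}

\section{Concluding Remarks}
\label{sect:concluding}

Our setting resembles the treatment of generalized colorings by Picasarri-Arrieta and Stiebitz \cite{PS}, which builds on \cite{BKT,GPR}. There a color is a vertex of a cover, each color has separate allowances for out-neighbors and in-neighbors, and a coloring is extended by fixing a partial transversal and reducing these allowances. In the present paper the two ends of an interval are analogous to the two allowances, and Lemma~\ref{lem:local} is a statement about the reduced instance. Our covers are not DP-covers, since the conflicts between two lists do not form a matching, and no theorem of \cite{PS} is used.

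Several ingredients have known sources. Bounding independent sets by resampling a neighborhood goes back to Shearer \cite{Shearer} and Alon \cite{Alon}. The proof of Theorem~\ref{thm:tamecol} follows the scheme of Molloy \cite{Molloy} in the form given by Bernshteyn \cite{Bernshteyn}. Bonamy, Kelly, Nelson, and Postle \cite{BKNP} combined this scheme with a Ramsey bound to save a factor of order $\sqrt{\log\Delta}$ for graphs of small clique number, and Lemma~\ref{lem:local} plays the role of that bound. In Proposition~\ref{prop:tame}, levels defined by a Neumann series are taken from Fan, Lu, and Chen \cite{FLC}. The separation of $X$ from $Y$ is as in \cite{PA}, and the conversion of backward arcs into edges is as in \cite{CDKWY}. The nested intervals, Theorem~\ref{thm:fill}, and its use in Section~\ref{sect:proofs} appear to be new.

Our results do not determine $f(k)$. By Corollary~\ref{cor:f} and \eqref{eq:known},
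\[
k(\log k)^{1/2-o(1)}\leq f(k)\leq(1+o(1))\,k\log_2k.
\]
The square root comes from Lemma~\ref{lem:local}. A proof that $f(k)$ has order $k\log k$ would imply the conjecture of Erd\H{o}s and Neumann-Lara. Our argument also needs $k$ to be very large, so it leaves the inequality $f(k)\geq k$ undecided for finitely many $k$. For the same reason, \eqref{eq:KP} is proved for all oriented graphs with a small $\varepsilon$, but with $\varepsilon=1/2$ only when $\Dm$ is large.

\end{document}
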